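# A Logic for Polynomial Time from Derandomisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether some logic captures polynomial time on unordered finite structures is the central question of descriptive complexity. It has two standard forms. Both ask for a decidable syntax that defines exactly the PTIME classes, and for one algorithm that evaluates each sentence in polynomial time. The second, *clocked* form also asks that the polynomial be computable from the sentence.

We show that the first form has a positive answer if promise-BPP equals promise-P, and hence if some language in E needs circuits of exponential size. The degree of the polynomial is computable from the sentence, so only an additive constant separates the result from the clocked form, which remains open. Without any hypothesis, the same logic has a randomised polynomial-time evaluation algorithm, and a variant with decidable syntax captures BPP. We also show that a relativising proof which needs no hypothesis would put graph isomorphism in BPP.

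## 1 Introduction

On ordered finite structures, fixed-point logic defines exactly the properties decidable in polynomial time [11, 21]. Chandra and Harel [4] asked whether the polynomial-time queries on unordered structures also have an effective syntax. Gurevich [10] restated this as a question about logics and conjectured a negative answer.

Most work on the question adds algorithmic power to fixed-point logic while respecting the symmetries of the input. Counting is insufficient [3], and so are rank operators over finite fields [16]. Ó Conghaile [18] used presheaf cohomology to distinguish the structures behind both lower bounds, and asked whether adding linear equations over $\mathbb Z$ to rank logic captures PTIME. Gkantzounis [7] has since shown that no fixed level of the cohomological equivalence coincides with isomorphism. A recent preprint [19] also separates Choiceless Polynomial Time [2] from PTIME.

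Two general conditions are known to yield a logic. One is a polynomial-time canonical form for graphs, for which the best known bound is quasi-polynomial [1]. The other, due to Chen and Flum [5], is the existence of a p-optimal propositional proof system. This gives a logic in the unclocked sense, but such proof systems are generally conjectured not to exist.

Here we obtain a logic from a hypothesis that is widely believed and does not mention isomorphism. We call it *majority fixed-point logic*, or MIFP.

**Theorem 1.** *MIFP has a decidable syntax and defines exactly the PTIME classes of finite structures. Suppose that promise-BPP equals promise-P. Then one deterministic algorithm decides $A\models\psi$ for all MIFP sentences $\psi$ and all structures $A$, in time*
$$p_\psi(|A|)+c_\psi .$$
*Here $p_\psi$ is a polynomial computable from $\psi$, and the constant $c_\psi$ depends only on $\psi$.*

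Under the hypothesis, MIFP therefore captures PTIME in the sense studied by Nash, Remmel and Vianu [17] and by Chen and Flum [5]. A proof that no logic does so would show that, for every $\varepsilon>0$, every language in E has circuits of size $2^{\varepsilon n}$ for infinitely many $n$.

Theorem 1 is conditional, and it gives no computable bound on $c_\psi$. It therefore does not refute the conjecture in Gurevich's own formulation, in which each machine comes with its clock.

The construction starts from fixed-point sentences that may use a linear order. The obstacle is that we cannot decide whether a sentence depends on the order. We give every sentence the value it takes under *most* orders. A few random orders then either reveal this value or prove that the sentence is order-dependent. We also arrange that an order-dependent sentence is false, for an easily checked reason, on all large structures. So once we have a proof of order-dependence we can afford exhaustive search, because this happens only finitely often for each sentence.

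Section 2 fixes definitions. Section 3 introduces MIFP and evaluates it with randomness. Section 4 gives an exact condition for MIFP to capture PTIME, deduces Theorem 1 and compares the construction with earlier ones. Section 5 treats other complexity classes and the need for a hypothesis. Section 6 lists open questions. The longer proofs are in the appendices.

## 2 Background and definitions

### 2.1 Structures & fixed-point logic

Structures are finite and non-empty, over a finite relational signature $\sigma$. Algorithms receive *labelled* structures, whose universe is $\{1,\dots,n\}$. These are encoded by $n$ in unary followed by the truth tables of the relations. A *class* of structures is always closed under isomorphism. A *clocked machine* is a Turing machine together with a polynomial at which it is stopped. Logarithms are to base 2.

We write IFP for inflationary fixed-point logic and use the Immerman–Vardi theorem in its usual effective form [11, 12, 21].

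**Fact 2.**

1. *From an IFP sentence one can compute a clocked machine that evaluates it.*
2. *From a clocked machine $M$ on labelled $\sigma$-structures one can compute an IFP sentence $\varphi$ over $\sigma\cup\{<\}$ with the following property. For each linear order $<$ on $A$, we have $(A,<)\models\varphi$ if and only if $M$ accepts the copy of $A$ labelled according to $<$.*

### 2.2 Logics capturing PTIME

A *logic* assigns to each signature a set of sentences, decidable uniformly in the signature. It assigns to each sentence $\psi$ a class $\mathrm{Mod}(\psi)$ of structures. We write $A\models\psi$ for $A\in\mathrm{Mod}(\psi)$.

**Definition 3.** A logic *captures PTIME* if the following hold.

- **(C1)** Every class in PTIME is $\mathrm{Mod}(\psi)$ for some sentence $\psi$.
- **(C2)** One algorithm decides $A\models\psi$ on every input $(\psi,A)$, and for each fixed $\psi$ it runs in time polynomial in $|A|$.

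The logic is *clocked* if a polynomial bounding this time can be computed from $\psi$.

Condition (C2) says that sentences can be compiled effectively into polynomial-time algorithms. A recent statement of the open problem in these terms appears in [8]. Nash, Remmel and Vianu [17] call the two notions *P-bounded* and *effectively P-bounded*. Gurevich [10] and Grohe [9] use the clocked one.

### 2.3 Circuits & derandomisation

For a Boolean circuit $C$, let $\mathrm{acc}(C)$ be the fraction of inputs it accepts. We call $C$ a *tautology* if $\mathrm{acc}(C)=1$. The equality of promise-BPP and promise-P is the following statement.

> **(D)** There is a deterministic polynomial-time algorithm $\mathsf{Gap}$ that accepts every circuit with $\mathrm{acc}(C)\ge 2/3$ and rejects every circuit with $\mathrm{acc}(C)\le 1/3$.

**Theorem 4** (Impagliazzo, Wigderson [13]). *Suppose that, for some $\varepsilon>0$, a language in $\mathrm E=\mathrm{DTIME}(2^{O(n)})$ needs circuits of size $2^{\varepsilon n}$ for all large $n$. Then (D) holds.*

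## 3 Fixed-point logic with a majority of orders

In this section we define MIFP, determine its expressive power and give a randomised evaluation algorithm. No hypothesis is used.

### 3.1 Defining the logic

Let $\varphi$ be an IFP sentence over $\sigma\cup\{<\}$. For a $\sigma$-structure $A$ with $n$ elements, put
$$\mu_\varphi(A)=\frac{1}{n!}\,\bigl|\{\text{linear orders}<\text{ on }A : (A,<)\models\varphi\}\bigr| .$$
We call $\varphi$ *invariant up to $m$* if $\mu_\varphi(B)\in\{0,1\}$ whenever $|B|\le m$. It is *order-invariant* if this holds for all $m$. Let
$$\lambda(n)=\lfloor\log\log(n+2)\rfloor .$$

**Definition 5.** The MIFP sentences over $\sigma$ are the expressions $\mathsf{Maj}\,\varphi$, where $\varphi$ is any IFP sentence over $\sigma\cup\{<\}$. We set
$$A\models\mathsf{Maj}\,\varphi\iff \varphi\text{ is invariant up to }\lambda(|A|)\ \text{ and }\ \mu_\varphi(A)>\tfrac12 .$$
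We call the first conjunct the *guard*.

The syntax is decidable, and both conjuncts depend only on the isomorphism type of $A$. So MIFP is a logic.

**Lemma 6.** *The guard can be tested in time bounded by a polynomial in $|A|$ that is computable from $\sigma$ and $\varphi$. If $\varphi$ is not order-invariant, then only finitely many labelled structures pass the guard.*

*Proof.* Let $\sigma$ have $s$ symbols of arity at most $a$, and write $n=|A|$ and $\lambda=\lambda(n)$. We evaluate $\varphi$ on every labelled structure of size at most $\lambda$, under every order. The number of evaluations is at most
$$\lambda\cdot 2^{s\lambda^a}\cdot\lambda!\ \le\ 2^{\lambda+s\lambda^a+\lambda^2}\ \le\ 2^{K+2^\lambda}\ \le\ 2^K(n+2),$$
where $K$ is computable from $s$ and $a$. The first claim follows from Fact 2.

If $\varphi$ depends on the order on some structure of size $m$, then the guard fails whenever $\lambda(n)\ge m$. This proves the second claim. ∎

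**Proposition 7.** *The classes definable in MIFP are exactly the classes in PTIME.*

*Proof.* A clocked machine deciding a class gives, by Fact 2, an order-invariant sentence $\varphi$. Then $\mathsf{Maj}\,\varphi$ defines that class.

Conversely, if $\varphi$ is order-invariant, we decide $\mathsf{Maj}\,\varphi$ by evaluating $\varphi$ under the order of the labels. Otherwise Lemma 6 shows that $\mathsf{Maj}\,\varphi$ has only finitely many labelled models. ∎

This proof does not give (C2), because we cannot decide which of the two cases applies. Testing the guard and then using the order of the labels is not enough either, since that procedure can give different answers on isomorphic inputs. We need an algorithm that is correct on every input.

### 3.2 Orders as inputs to a circuit

Let $A$ be labelled, with $n$ elements, and put $\ell=2\lceil\log n\rceil+7$. A string $r\in\{0,1\}^{n\ell}$ gives each element an $\ell$-bit key. Let $<_r$ order the elements by key, breaking ties by label. By Fact 2 we can construct a circuit $C_{\varphi,A}$ such that
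$$C_{\varphi,A}(r)=1\iff (A,<_r)\models\varphi .$$
The construction takes time bounded by a polynomial computable from $\varphi$.

**Lemma 8.** $|\mathrm{acc}(C_{\varphi,A})-\mu_\varphi(A)|\le 1/256$. *If $\varphi$ is order-invariant, then $C_{\varphi,A}$ computes a constant function.*

*Proof.* Two keys coincide with probability at most $\binom n2 2^{-\ell}\le 1/256$. Conditioned on all keys being distinct, $<_r$ is uniformly distributed. The second claim holds because every $<_r$ is a linear order. ∎

### 3.3 A randomised evaluation algorithm

**Theorem 9.** *One randomised algorithm decides $A\models\psi$ for all MIFP sentences $\psi$, with error probability at most $2^{-|A|-1}$. For each fixed $\psi$, its running time is polynomial in $|A|$ for every outcome of the coin tosses.*

*Proof.* Let $\psi=\mathsf{Maj}\,\varphi$ and $n=|A|$. Reject if the guard fails. Otherwise let $b\in\{0,1\}$ be the value of $\varphi$ under the order of the labels, and evaluate $C_{\varphi,A}$ on $2n+2$ random strings. If all the values equal $b$, output $b$. If not, compute $\mu_\varphi(A)$ by trying all orders and give the exact answer.

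If $b$ is the wrong answer, then at most half of the orders give the value $b$. By Lemma 8, the algorithm then errs with probability at most
$$(1/2+1/256)^{2n+2}\le 2^{-n-1}.$$

For order-invariant $\varphi$, the exhaustive search is never reached. For any other $\varphi$, Lemma 6 shows that it is reached on only finitely many inputs. ∎

## 4 Capturing PTIME

The algorithm of Theorem 9 uses randomness only to confirm that a circuit which looks constant takes that value on most inputs. In this section we show that doing this deterministically is exactly what MIFP needs.

### 4.1 Majority certifiers

**Definition 10.** A *majority certifier* is a deterministic algorithm $V$ on circuits, not required to halt, with two properties.

- **(V1)** If $V$ accepts $C$, then $\mathrm{acc}(C)>1/2$.
- **(V2)** For every polynomial-time decidable set $T$ of tautologies, there is a polynomial $p$ such that $V$ accepts each $C\in T$ within $p(|C|)$ steps.

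Given $V$, we evaluate $\mathsf{Maj}\,\varphi$ on a labelled structure $A$ as follows.

1. If the guard fails, reject.
2. Let $b$ be the value of $\varphi$ under the order of the labels. Construct the circuit $D_{\varphi,A}$ that accepts $(r,r')$ exactly when $C_{\varphi,A}(r)=C_{\varphi,A}(r')=b$.
3. Run $V$ on $D_{\varphi,A}$ in parallel with an exhaustive computation of $\mu_\varphi(A)$. If $V$ accepts first, output $b$. Otherwise wait for $\mu_\varphi(A)$, and accept if and only if it exceeds $1/2$.

We call this algorithm $\mathsf{Eval}_V$.

**Lemma 11.** *$\mathsf{Eval}_V$ halts with the correct answer on every input. If $\varphi$ is order-invariant, then every $D_{\varphi,A}$ is a tautology. If it is not, then only finitely many $A$ get past step 1.*

*Proof.* The exhaustive computation ensures that the algorithm halts. If $V$ accepts $D_{\varphi,A}$, then (V1) gives $\Pr_r[C_{\varphi,A}(r)=b]>1/\sqrt2$. By Lemma 8, the fraction of orders under which $\varphi$ has value $b$ exceeds $1/\sqrt2-1/256>1/2$. Hence $b$ is correct. The other two claims are Lemmas 8 and 6. ∎

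**Theorem 12.** *MIFP captures PTIME if and only if a majority certifier exists.*

*Proof.* See Appendix A. ∎

### 4.2 The main theorem

*Proof of Theorem 1.* The first sentence follows from Definition 5 and Proposition 7.

Assume (D). On input $C$, let $V$ run $\mathsf{Gap}$ on the conjunction of two copies of $C$ with disjoint inputs. If $V$ accepts, then $\mathrm{acc}(C)^2>1/3$, so $\mathrm{acc}(C)>1/2$. Moreover, $V$ accepts all tautologies and runs within one fixed polynomial. So $V$ is a majority certifier, and $\mathsf{Eval}_V$ is correct by Lemma 11.

Let $\psi=\mathsf{Maj}\,\varphi$. We can compute a polynomial $p_\psi$ that bounds the time for steps 1 and 2, together with step 3 up to the moment when $V$ halts.

If $\varphi$ is order-invariant, then $V$ always accepts, and we take $c_\psi=0$. Otherwise only finitely many inputs get past step 1, and we let $c_\psi$ bound the running time on those inputs. ∎

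Combining this with Theorem 4 gives the following.

**Corollary 13.** *If, for some $\varepsilon>0$, a language in E needs circuits of size $2^{\varepsilon n}$ for all large $n$, then there is a logic capturing PTIME in the sense of Definition 3.*

### 4.3 Other logics based on order-invariance

The ingredients of MIFP have predecessors.

Gurevich [10] describes a logic, usually credited to Blass and Gurevich, in which a sentence can hold in $A$ only if it is invariant up to $|A|$. Nash, Remmel and Vianu [17] asked whether it satisfies (C2). Chen and Flum [5] proved that it does exactly when p-optimal proof systems exist. That condition is equivalent to Definition 10 with (V1) strengthened to $\mathrm{acc}(C)=1$; see [5, 20]. Theorem 12 is modelled on their equivalence.

Eickmeyer and Grohe [6] used random orders to show that randomised fixed-point logic with counting defines exactly the BPP classes. Their sentences must satisfy an undecidable gap condition. Testing an undecidable condition only on very small inputs is a device familiar from Ladner's theorem [15].

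To our knowledge, the way these are combined is new. A guard at size $|A|$ makes the semantics invariant, but it appears to be expensive to test. A guard at size $\lambda(|A|)$ is cheap, but it leaves a finite range of sizes on which the order matters. Majority gives an invariant meaning on that range. An algorithm can then certify a majority without certifying invariance.

## 5 The reach and limits of the method

In this section we refine Theorem 1, apply the construction to other complexity classes, and explain why the hypothesis will be hard to remove.

### 5.1 Closure properties and a quasi-polynomial clock

MIFP has only sentences, but the usual closure properties are easy to add. Extend IFP by formulas $(\mathsf{Maj}\,\varphi)[\Phi](\bar y)$. Here $\Phi$ is an interpretation in the extended logic with parameters $\bar y$, and the formula says that the interpreted structure satisfies $\mathsf{Maj}\,\varphi$.

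The resulting logic is closed under connectives, quantifiers, fixed points and interpretations. It defines every PTIME query, since the arguments of a query can be passed as singleton relations. Evaluating a fixed formula takes polynomially many calls to $\mathsf{Eval}_V$, for finitely many sentences, on structures of polynomial size. So under (D) this logic also captures PTIME, with a computable exponent.

Exhaustive search on the exceptional inputs can also be avoided.

**Proposition 14.** *Assume (D). There is a logic satisfying the conclusions of Theorem 1 whose evaluation algorithm also obeys, on every input, a quasi-polynomial time bound computable from the sentence.*

*Proof.* See Appendix B. ∎

### 5.2 Logics for other complexity classes

For randomised polynomial time, no hypothesis is needed. The next theorem gives a decidable syntax for the classes described by Eickmeyer and Grohe [6].

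**Theorem 15.** *There is a logic that defines exactly the classes in BPP. One randomised algorithm evaluates all its sentences, with error probability at most $2^{-|A|-1}$, and for each fixed sentence it runs in expected polynomial time.*

*Proof.* See Appendix B. ∎

For logarithmic space we use the following hypothesis.

> **(H)** A logspace algorithm prints, on input $1^s$, a list of $s$-bit strings with this property: every circuit of size at most $s$ that rejects at least half of its inputs rejects a prefix of some string on the list.

By the space-efficient form of Theorem 4, due to Klivans and van Melkebeek [14], (H) holds if some language in $\mathrm{DSPACE}(O(n))$ needs circuits of size $2^{\varepsilon n}$ for all large $n$.

Capturing L is defined as in Definition 3, with logarithmic space in place of polynomial time. For NL, the evaluation algorithm is nondeterministic.

**Theorem 16.** *If (H) holds, then there are logics capturing L and NL.*

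*Proof.* See Appendix B. ∎

### 5.3 The need for a hypothesis

Definition 3 can be read relative to an oracle $O$, by giving every algorithm in it access to $O$.

If we use clocked oracle machines in place of IFP sentences, the proof of Theorem 1 works for every oracle relative to which (D) holds. A polynomial-time canonical form would give a logic relative to all oracles. The following is a partial converse to that last statement.

**Theorem 17.** *If for every oracle $O$ some logic captures $\mathrm{PTIME}^O$, then graph isomorphism is in BPP.*

*Proof.* See Appendix C. ∎

The conclusion concerns ordinary graph isomorphism, with no oracle. So an unconditional, relativising construction of a logic, clocked or not, would improve Babai's bound to randomised polynomial time.

## 6 Conclusions & future work

We have shown that the standard derandomisation hypothesis yields a logic capturing PTIME, with a computable exponent for each sentence. If the evaluation algorithm may toss coins, no hypothesis is needed. The construction uses neither canonical forms nor isomorphism tests. Three questions remain.

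**The clocked problem.** The constant $c_\psi$ depends on the smallest structure on which the sentence depends on the order. The size of that structure has no computable bound, because order-invariance is undecidable.

**Question 18.** Does (D) imply that a clocked logic captures PTIME?

**Weaker hypotheses.** A majority certifier needs to be fast only on easily recognised sets of tautologies.

**Question 19.** Does the equality of the language classes P and BPP imply that a majority certifier exists?

**Natural operators.** The guard of MIFP refers to structures other than the input. The logic therefore says little about which operations efficient invariant algorithms need, which is the concern of work on rank operators and cohomology [16, 18].

**Question 20.** Under (D), is PTIME captured by an extension of IFP with the vectorised quantifiers of finitely many polynomial-time problems?

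## A Proof of Theorem 12

**From a certifier to an evaluation algorithm.** Let $V$ be a majority certifier. Condition (C1) is Proposition 7, and $\mathsf{Eval}_V$ is correct by Lemma 11. It remains to bound its running time for a fixed $\varphi$.

If $\varphi$ is not order-invariant, then all but finitely many inputs are rejected in step 1, which takes polynomial time.

Suppose that $\varphi$ is order-invariant. We may construct $D_{\varphi,A}$ so that it begins with a block of unused gates spelling out the encoding of $A$. The set
$$T_\varphi=\{D_{\varphi,A} : A\text{ a labelled }\sigma\text{-structure}\}$$
is then decidable in polynomial time: read off $A$, rebuild the circuit and compare. By Lemma 11 it consists of tautologies. By (V2), $V$ accepts $D_{\varphi,A}$ in time polynomial in its size, and hence in $|A|$. So step 3 ends in polynomial time.

**From an evaluation algorithm to a certifier.** Let $U$ witness (C2) for MIFP.

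Encode circuits as binary words, so that a circuit with $m$ inputs has length at least $2m$. Let $A_C$ be the word structure of $C$. Its signature has a linear order $\prec$, distinct from $<$, and a unary relation marking the ones. Write $a_1\prec a_2\prec\cdots$ for its elements.

A second linear order $<$ on $A_C$ determines a string $x(<)\in\{0,1\}^m$, whose $i$th bit is 1 exactly when $a_{2i-1}<a_{2i}$. Exchanging the places of $a_{2i-1}$ and $a_{2i}$ in $<$ flips that bit and no other. Hence $x(<)$ is uniformly distributed when $<$ is.

For each clocked machine $M$ on words, Fact 2 lets us compute an IFP sentence $\varphi_M$ saying:

> if the structure is the word structure of a circuit $C$ accepted by $M$, then $C(x(<))=1$.

For every circuit $C$ accepted by $M$, we have $\mu_{\varphi_M}(A_C)=\mathrm{acc}(C)$.

The *$M$-test* on $C$ first runs $M$ on $C$. If $M$ accepts, it runs $U$ on $(\mathsf{Maj}\,\varphi_M,A_C)$, and it succeeds if $U$ accepts. Enumerate the clocked machines as $M_1,M_2,\dots$. For $j=1,2,\dots$, let $V$ run each of the first $j$ tests for $j$ steps, accepting as soon as one succeeds.

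If the $M$-test succeeds, then $\mathrm{acc}(C)=\mu_{\varphi_M}(A_C)>1/2$. This gives (V1).

For (V2), let $M$ decide a set $T$ of tautologies. Then $\varphi_M$ holds in every ordered structure, so $A_C\models\mathsf{Maj}\,\varphi_M$. By (C2), the $M$-test succeeds in polynomial time on each $C\in T$. Interleaving the tests adds only polynomial overhead. ∎

## B Proofs omitted from Sections 5.1 and 5.2

*Proof of Proposition 14.* Babai [1] gives a quasi-polynomial-time map that sends each labelled graph to an isomorphic one and sends isomorphic graphs to the same graph. The standard encoding of structures as graphs turns this into such a map $\mathrm{can}$ for $\sigma$-structures, with a time bound computable from $\sigma$.

Keep the syntax of MIFP, and change the semantics to
$$A\models'\mathsf{Maj}\,\varphi\iff\text{the guard holds and }\mathsf{Gap}\text{ accepts }C_{\varphi,\mathrm{can}(A)} .$$
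This is invariant under isomorphism. For order-invariant $\varphi$ it agrees with Definition 5, and for other $\varphi$ there are finitely many labelled models. So Proposition 7 still holds.

Take $V$ as in the proof of Theorem 1, and change step 3 of $\mathsf{Eval}_V$ as follows. If $V$ accepts $D_{\varphi,A}$, output $b$. Otherwise compute $\mathrm{can}(A)$ and apply the definition.

Suppose that $V$ accepts. Applying Lemma 8 to both $A$ and $\mathrm{can}(A)$ gives
$$\Pr_r\bigl[C_{\varphi,\mathrm{can}(A)}(r)=b\bigr]>\frac1{\sqrt2}-\frac{2}{256}>\frac23 .$$
So $\mathsf{Gap}$ also answers $b$, and the algorithm is correct. The time analysis of Theorem 1 is unchanged, and every run now has a computable quasi-polynomial bound. ∎

*Proof of Theorem 15.* The sentences are $\mathsf{Maj}\,\varphi$, where $\varphi$ is an IFP sentence over $\sigma\cup\{<,R\}$ and $R$ is a new relation symbol of any arity $k$. Let $\mu_\varphi(A)$ be the probability that $(A,<,R)\models\varphi$, for independent and uniform $<$ and $R\subseteq A^k$.

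Call $\varphi$ *gapped up to $m$* if $\mu_\varphi(B)\notin(1/3,2/3)$ whenever $|B|\le m$, and *gapped* if this holds for all $m$. Set
$$A\models\mathsf{Maj}\,\varphi\iff\varphi\text{ is gapped up to }\lambda(|A|)\text{ and }\mu_\varphi(A)>\tfrac12 .$$
The count in Lemma 6, applied to $\sigma\cup\{R\}$, shows that this guard can be tested in polynomial time. If $\varphi$ is not gapped, only finitely many labelled structures pass it.

**Expressive power.** A gapped sentence defines a class in BPP, by sampling. Any other sentence has finitely many labelled models.

Conversely, let a class be decided with error at most $1/3$ by a polynomial-time machine that uses at most $n^k$ random bits when $n\ge2$. By Fact 2, some $\varphi$ simulates this machine, reading the random bits from $R$ in lexicographic order and treating one-element structures by table. This $\varphi$ is gapped, and $\mathsf{Maj}\,\varphi$ defines the class.

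**Evaluation.** Compute a polynomial $d(n)\ge n+1$ such that $\mu=\mu_\varphi(A)$ can be found exactly in time $2^{d(n)}$. Test the guard, and then draw $100\,d(n)$ independent pairs $(<_r,R)$. Let $\hat\mu$ be the fraction that satisfy $\varphi$. If $|\hat\mu-1/2|>1/12$, accept exactly when $\hat\mu>1/2$. Otherwise compute $\mu$ exactly.

As in Lemma 8, the expectation of $\hat\mu$ is within $1/256$ of $\mu$. Since $1/12-1/256>1/13$, Hoeffding's inequality gives
$$\Pr\bigl[|\hat\mu-\mu|\ge 1/12\bigr]\le 2e^{-200\,d(n)/169}\le 2^{-d(n)} .$$
The algorithm errs only within this event.

If $\varphi$ is gapped, then $|\mu-1/2|\ge1/6$, so the exact computation also occurs only within this event. It then contributes a constant to the expected time. If $\varphi$ is not gapped, the exact computation occurs on only finitely many inputs. ∎

*Proof of Theorem 16.* On ordered structures, deterministic transitive closure logic captures L and transitive closure logic captures NL, both with effective translations into machines [12]. Use one of them in place of IFP in Definition 5. The proof of Proposition 7 gives (C1).

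The guard can be tested in space polynomial in $\lambda(n)$, which is $O(\log n)$ for fixed $\varphi$. If it holds, compute $b$ as in step 2 of $\mathsf{Eval}_V$. Let $s(n)$ be a polynomial, computable from $\varphi$, that bounds the size of $D_{\varphi,A}$.

For each string on the list that (H) provides for $s(n)$, take the prefix $(r,r')$ of the appropriate length. Evaluate $\varphi$ on $(A,<_r)$ and on $(A,<_{r'})$. The keys have $O(\log n)$ bits and can be recomputed when needed, so this takes logarithmic space. In the case of NL, closure under complement lets us compute each value by a procedure on which some path returns the correct value and every other path returns it or aborts.

If all the values equal $b$, then (H) gives $\mathrm{acc}(D_{\varphi,A})>1/2$. The calculation in Lemma 11 then shows that $b$ is correct, and we output it. Otherwise we compute $\mu_\varphi(A)$ exhaustively. For each $\varphi$ this happens on only finitely many inputs, so the space used is $O(\log n)$. ∎

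## C Proof of Theorem 17

For a labelled graph $G$ and a permutation $\pi$ of its vertices, write $G^\pi$ for the relabelled graph. We first show that a weak form of canonisation suffices for testing isomorphism.

**Lemma 21.** *Let $t$ be a polynomial. Suppose that a polynomial-time algorithm assigns to each labelled $n$-vertex graph $G$ a set $Q(G)$ of at most $t(n)$ labelled $n$-vertex graphs. Put*
$$q_G(H)=\Pr_\pi\,[H\in Q(G^\pi)] .$$
*Suppose that for every sufficiently large $G$ there is $H\cong G$ with $q_G(H)\ge 1/t(n)$. Then graph isomorphism is in BPP.*

*Proof.* Let $G_0$ and $G_1$ have $n$ vertices, with $n$ large. For $u\in\{0,1\}^n$, let $X_u$ be the graph with $n$ components whose $i$th component is $G_{u_i}$ together with $i$ new vertices adjacent to everything else in that component.

The components have different sizes. Each determines $G_{u_i}$ up to isomorphism, by deleting $i$ universal vertices. So the graphs $X_u$ are all isomorphic if $G_0\cong G_1$, and pairwise non-isomorphic otherwise.

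Let $N$ be their common number of vertices. Write $t=t(N)$ and $q_u=q_{X_u}$, and let $0$ denote the all-zero word.

If $G_0\cong G_1$, then $q_u=q_0$ for every $u$.

Suppose that $G_0\not\cong G_1$. For each $u$, choose $H_u\cong X_u$ with $q_u(H_u)\ge1/t$. These $2^n$ graphs are distinct. Since $\sum_H q_0(H)\le t$, at most $2t^2$ graphs $H$ have $q_0(H)\ge 1/(2t)$. Thus, for a random $u$,
$$q_u(H_u)-q_0(H_u)>\frac1{2t}$$
with probability at least $1-2t^2/2^n$, which tends to 1.

The algorithm picks a random $u$. It estimates $q_u$ and $q_0$ by running $Q$ on $100t^2(N^2+10)$ random relabellings of each of $X_u$ and $X_0$. Graphs that never appear get the estimate 0. Uniform permutations can be generated from coin tosses with negligible probability of failure.

By Hoeffding's inequality and a union bound over the at most $2^{N^2}$ graphs $H$, all the estimates are within $1/(10t)$ with probability at least $0.99$. The algorithm answers "non-isomorphic" exactly when the two estimates for some $H$ differ by more than $1/(4t)$.

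When the estimates are accurate, they differ by at most $1/(5t)$ in the isomorphic case. In the non-isomorphic case, the displayed inequality makes the estimates for $H_u$ differ by more than $3/(10t)$. ∎

*Proof of Theorem 17.* Assume that graph isomorphism is not in BPP. We construct an oracle $O$ for which no logic captures $\mathrm{PTIME}^O$.

Enumerate the oracle machines as $U_1,U_2,\dots$. Suppose that a logic captured $\mathrm{PTIME}^O$. By letting its evaluation algorithm reject non-sentences, we would get an index $e$ with two properties.

1. For every word $\psi$, the machine $U_e^O(\psi,\cdot)$ gives the same answer on isomorphic graphs.
2. Every class of graphs in $\mathrm{PTIME}^O$ is decided by $U_e^O(\psi,\cdot)$ in polynomial time, for some $\psi$.

The oracle will be a set of pairs $(e,G)$, with $G$ a labelled graph. We write $O_e=\{G:(e,G)\in O\}$.

We build $O$ in stages, maintaining a number $m$ and a finite set $F$ of pairs whose graphs have at most $m$ vertices. Later stages add only pairs with larger graphs. Some indices will be declared *dead*. For every other index $e$, the set $F_e$ stays closed under isomorphism. Initially $F$ is empty and $m=0$.

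There is one stage for each triple $(e,\psi,c)$ with $c\ge1$. We skip it if $e$ is dead. Otherwise put $t(n)=n^c+c$, and let $M$ be $U_e(\psi,\cdot)$, stopped without an answer if it exceeds $t(n)$ steps. For a graph $G$ with more than $m$ vertices, let
$$F[G]=F\cup\{(e,H):H\cong G\}.$$

**Case 1.** For some such $G$, either $M^F(G)$ does not reject or $M^{F[G]}(G)$ does not accept.

Replace $F$ by the oracle used in the failing computation. Then increase $m$ beyond the size of $G$ and of every graph queried in that computation. This ensures that $U_e^O(\psi,\cdot)$ does not decide $O_e$ within time $t$.

**Case 2.** Case 1 does not apply, but there are isomorphic $G$ and $G'$, with more than $m$ vertices, such that no pair $(e,H)$ with $H\cong G$ is queried by both $M^F(G)$ and $M^{F[G]}(G')$.

Since $F[G]=F[G']$ and Case 1 fails, the first of these computations rejects and the second accepts. Add to $F$ exactly those pairs $(e,H)$ with $H\cong G$ that the second computation queries. Both computations run unchanged on the new oracle. Increase $m$ beyond the size of $G$ and of every graph they query, and declare $e$ dead. Property 1 now fails for $e$.

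**One of the cases applies.** Suppose that neither does. Let $Q(G)$ consist of the graphs $H$, with the same number of vertices as $G$, for which $M^F(G)$ queries $(e,H)$. As $F$ is finite, $Q$ is computable in polynomial time without an oracle.

Fix $G$ with $n>m$ vertices. Let $S$ be the set of copies $H$ of $G$ for which $M^{F[G]}(G)$ queries $(e,H)$, so that $|S|\le t(n)$. Since Case 2 fails for each pair $(G^\pi,G)$, every set $Q(G^\pi)$ meets $S$. Hence some $H\in S$ has $q_G(H)\ge1/t(n)$. Lemma 21 then puts graph isomorphism in BPP, contrary to our assumption.

Finally, let $O$ be the union of the sets $F$, and suppose that $e$ has properties 1 and 2. By property 1, $e$ never dies. So $O_e$ is closed under isomorphism, and it lies in $\mathrm{PTIME}^O$. By property 2, there are $\psi$ and $c$ such that $U_e^O(\psi,\cdot)$ decides $O_e$ within time $n^c+c$. But Case 1 applied at stage $(e,\psi,c)$, which rules this out. ∎
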